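\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
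\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\lap}{\triangle}
\newcommand{\bs}{\backslash}
\newcommand{\id}{\mathbf{1}}

\begin{document}
\title[Quantum unique ergodicity without Hecke operators]
{Quantum Unique Ergodicity for products of hyperbolic planes with one subpolynomial spectral parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a compact irreducible quotient of a product of $d\geq2$ hyperbolic planes. We show that every sequence of joint eigenfunctions of the partial Laplacians becomes equidistributed, provided that the smallest spectral parameter grows more slowly than every positive power of the largest. No Hecke symmetry is assumed. Brooks and Lindenstrauss proved this for $d=2$ when the smaller parameter is bounded. The result extends to quasimodes of logarithmic width, and for these the range is optimal. In place of measure classification we use a finitary rigidity theorem, which we derive from the discretized product theorem.
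\end{abstract}

\maketitle

\section*{introduction}
The Quantum Unique Ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS} predicts that on a compact manifold of negative curvature the mass of Laplacian eigenfunctions equidistributes, with no exceptional subsequences. Silberman and Venkatesh \cite{SV} raised the corresponding question in higher rank, for joint eigenfunctions of the invariant differential operators.

The first case to consider, studied already in \cite{Lin01}, is $X=\Gamma\bs\calH$, where $\calH=\bbH^d$, $d\geq2$, and $\Gamma$ is an irreducible co-compact lattice in $\calG=\PSL(2,\bbR)^d$. A joint eigenfunction now has $d$ spectral parameters, defined by $(\lap_j+\frac14+r_j^2)\phi=0$. Its microlocal lift lives near a generalized energy shell $\Sigma(\bfE)$, on which the $d$ partial energies are constant. Kelmer \cite{Kel} proved that almost all eigenfunctions in a unit spectral window equidistribute on their shell. The problem is to pass from almost all eigenfunctions to all of them.

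For Hecke eigenfunctions on congruence quotients this is achieved by the method of Lindenstrauss \cite{Lin06} and Bourgain and Lindenstrauss \cite{BoL}; see Shem-Tov and Silberman \cite{SS}. Since the multiplicities are not known to be small, this does not cover an arbitrary eigenfunction.

Without Hecke operators there are two main results. When all the $r_j$ are of the same order of magnitude, the entropy bound of Anantharaman and Silberman \cite{AS}, together with the measure classification of \cite{Lin06}, shows that at least half of the mass of a quantum limit is uniformly distributed. At the other extreme, Brooks and Lindenstrauss \cite{BL} proved QUE for $d=2$ when $r_1\to\infty$ and $r_2$ is \emph{bounded}, and they expressed the hope of treating sequences in which both parameters grow. A diagonal argument based on their theorem lets $r_2$ grow, but only at an unspecified rate.

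In this paper we prove QUE, for every $d\geq2$ and every irreducible co-compact lattice, whenever $\min_j|r_j|\leq(\max_j|r_j|)^{o(1)}$. We do not prove the conjecture in the remaining range, where the logarithms of the parameters are comparable. We do show that the boundary between the two ranges is exactly where QUE breaks down for quasimodes of logarithmic width.

\begin{rem}
The difficulty with a growing $r_2$ is the following. The eigenvalue equation in the second factor prevents concentration only at scales finer than a power of $1/r_2$, and these scales disappear in the limit. The limit measure inherits a lower bound for its total entropy. Measure classification, however, requires positive entropy on almost every ergodic component. A bound at fine scales does not give this, because an orbit may alternate, on an intermediate time scale, between equidistributed stretches and stretches of zero entropy. We therefore prove a rigidity theorem which applies before the limit is taken.
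\end{rem}

\subsection*{Results}
Let $Y=\Gamma\bs\calG$, and normalize the invariant measures on $X$ and $Y$ to have mass one. Fix an orthonormal basis $\{\phi_k\}$ of joint eigenfunctions. Their parameters $r_k$ lie in $\calR^d$, where $\calR=[0,\infty)\cup i(0,\frac12]$. For $\bfL\in\calR^d$ and $\omega\geq0$ put
\begin{gather*}
\calV(\bfL,\omega)=\operatorname{span}\set{\phi_k\colon\norm{r_k-\bfL}_\infty\leq\omega},\\
L_-=2+\min_j|L_j|,\qquad L_+=2+\max_j|L_j|.
\end{gather*}
We call the elements of $\calV(\bfL,\omega)$ quasimodes of width $\omega$. The case $\omega=0$ is that of exact eigenfunctions. We identify $\Sigma(\bfE)$ with $Y/\prod_{E_j=0}K_j$, where $K_j$ is the rotation group in the $j$'th factor. The microlocal lift $S_\phi$ is recalled in Section \ref{sFourier}. Throughout, the index of a sequence is omitted from the notation.

\begin{thm}\label{tQUE}
Consider a sequence of unit vectors $\phi\in\calV(\bfL,\omega)$ along which
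\[\frac{\log L_-}{\log L_+}\to0\qquad\text{and}\qquad\omega\log L_-\to0.\]
Then $|\phi|^2dz$ converges weakly to the volume measure of $X$. If in addition $(|L_1|^2,\ldots,|L_d|^2)/\norm{\bfL}^2\to\bfE$, then
\[S_\phi(f)\to\int_{\Sigma(\bfE)}f\,d\mathrm{vol}\qquad\text{for all }f\in C^\infty(\Sigma(\bfE)).\]
\end{thm}

For $d=2$ and $L_-$ bounded this is the theorem of \cite{BL}. For exact eigenfunctions it gives the following uniform statement.

\begin{cor}\label{cUniform}
For any $f\in C(X)$ and $\epsilon>0$ there is $\theta>0$ such that every normalized joint eigenfunction whose parameter $\bfL$ satisfies $L_-\leq L_+^\theta$ obeys
\[\left|\int_Xf|\phi|^2dz-\int_Xf\,dz\right|\leq\epsilon.\]
\end{cor}

The hypotheses of Theorem \ref{tQUE} are sharp in the following sense.

\begin{thm}\label{tSCAR}
Let $\Gamma$ be torsion free. There are a compact flat $Z\subset X$ and a constant $C$ with the following property. For any sequence of real $\bfL$ with $L_-\to\infty$ there are, from some point on, parameters $\bfL'$ with $\norm{\bfL'-\bfL}\leq C$ and unit vectors $\phi\in\calV(\bfL',C/\log L_-)$ such that every weak limit of $|\phi|^2dz$ gives $Z$ mass at least $\frac12$.
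\end{thm}

So the width $o(1/\log L_-)$ cannot be replaced by $O(1/\log L_-)$. Moreover, quasimodes of width $O(1/\log L_+)$ always equidistribute when $\log L_-=o(\log L_+)$, and they can scar as soon as $\log L_-\gg\log L_+$. Theorem \ref{tSCAR} is a higher rank analogue of constructions of Brooks \cite{Br}, Eswarathasan and Nonnenmacher \cite{EN}, and Eswarathasan and Silberman \cite{ES}.

\begin{rem}
A sum of boundedly many orthogonal, equidistributing functions cannot put mass on $Z$. Hence QUE for all joint eigenfunctions would force the number of distinct joint eigenvalues in the windows of Theorem \ref{tSCAR} to tend to infinity. We do not know how to prove even this when the $\log L_j$ are comparable.
\end{rem}

The main new ingredient is a statement about measures. Write $\calG=G_1\times\cdots\times G_d$, and let $Tx=xa$ be the right translation on $Y$ by $a=\operatorname{diag}(e^{1/2},e^{-1/2})\in G_1$. Let $G_2(t)$ be the set of $g\in G_2$ which move $i\in\bbH$ by a distance of at most $t$. We say that a Borel set $B\subset Y$ is \emph{$(t,\kappa)$-sparse} if
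\[\left|\set{g\in G_2(t)\colon xg\in B}\right|\leq e^{\kappa t}\qquad\text{for all }x\in B,\]
where $|\cdot|$ is Haar measure. For comparison, $|G_2(t)|\asymp e^t$.

\begin{thm}\label{tRIGID}
Let $\mu$ run through a sequence of probability measures on $Y$ whose weak limit $\mu_\infty$ is not the Haar measure. Let $R\to\infty$ be integers such that $R\norm{T_*\mu-\mu}\to0$ in total variation. Then there is $w>0$ such that for every $\kappa>0$ there is $C\geq1$ for which the following holds. For all but finitely many terms of the sequence, there are $t\in[R,CR]$ and a $(t,\kappa)$-sparse set $B$ with $\mu(B)\geq w$.
\end{thm}

This is a finitary counterpart of the theorem of \cite{Lin06} that positive entropy and recurrence along $G_2$ force Haar measure. It says that recurrence at an exponential rate suffices, even if it is seen only at distances which tend to infinity along the sequence. No entropy hypothesis is needed, and the proof does not use \cite{Lin06}.

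\section{Background and Notation}

\subsection{The hyperbolic plane}
Let $G=\PSL(2,\bbR)$, with a left invariant Riemannian metric, and let $U_\delta$ be the open ball of radius $\delta$ about the identity. Haar measure on $G$ is hyperbolic area times the probability measure on the rotation group $K$. We write $\norm g$ for the operator norm of a lift of $g$ to $\mathrm{SL}(2,\bbR)$.

On $\bbP^1(\bbC)$ we use the metric $\dist([u],[v])=|u\wedge v|/(|u||v|)$, for which $g$ is $\norm g^2$-Lipschitz. On the boundary circle $\bbP^1(\bbR)$, $|A|$ denotes length. The components of $g\in\calG$ are denoted by $g^{(1)},\ldots,g^{(d)}$.

\subsection{Irreducible lattices}\label{sLattices}
Irreducibility implies that $\Gamma$ projects densely to $\calG/G_1$. We need two further facts.

The first is arithmeticity \cite{Mar}. There are a totally real field $F$ and a quaternion division algebra $\calA$ over $F$, split at exactly $d$ real places, such that $\Gamma$ lies in the image of $\calA^\times$ and is commensurable with the image of the norm one group of an order. The commutator of two elements of $\Gamma$ is thus a well defined element of $\calA$ of norm one. Some power of it lies in the order, so its trace is an algebraic integer of $F$.

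The second is the rapid decay property, proved by Chatterji \cite{Cha} for co-compact lattices in products of rank one groups. Let $\lambda$ be the regular representation of $\Gamma$. If $\eta$ is a function on $\Gamma$ supported on elements of word length at most $t\geq1$, then
\begin{equation}\label{eRD}
\norm{\lambda(\eta)}\ll t^{O(1)}\norm\eta_{\ell^2}.
\end{equation}

\subsection{Fourier decomposition}\label{sFourier}
We use the conventions of \cite{Kel}. For $n\in\bbZ^d$ let $\calF_n$ be the space of smooth functions on $Y$ satisfying $f(xk_\theta)=e^{2in\cdot\theta}f(x)$, where $k_\theta\in\prod K_j$ is the rotation with angles $\theta\in(\bbR/\pi\bbZ)^d$. The raising and lowering operators $E_j^\pm$ map $\calF_n$ to $\calF_{n\pm e_j}$. The adjoint of $E_j^+$ is $-E_j^-$, and $H_j=\frac12(E_j^++E_j^-)$ is differentiation along $\operatorname{diag}(1,-1)$ in the $j$'th factor. Thus $a=\exp(H_1/2)$.

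Let $\calJ\subset\set{1,\ldots,d}$, and let $\phi$ be a joint eigenfunction with $r_j$ real for $j\in\calJ$. Define $\phi_n\in\calF_n$ for $n\in\bbZ^\calJ$ by $\phi_0=\phi$ and
\[E_j^\pm\phi_n=(2ir_j+1\pm2n_j)\phi_{n\pm e_j}.\]
Extend $\phi\mapsto\phi_n$ linearly to the span of such eigenfunctions. Each of these maps is an isometry, because $E_j^-E_j^+\phi_n=-|2ir_j+1+2n_j|^2\phi_n$ for an eigenfunction. For smooth $f$ invariant under $\prod_{j\notin\calJ}K_j$, the microlocal lift \cite{Zel,Lin01,Kel} is
\[S_\phi(f)=\sum_{n\in\bbZ^\calJ}\pr{f\phi_n}{\phi_0}.\]
It equals $\int_Xf|\phi|^2dz$ when $f$ is a function on $X$. For unit $\phi$ and $f=\sum_mf_m$ with $f_m\in\calF_m$ we have $|S_\phi(f)|\leq\sum_m\norm{f_m}_\infty$. It therefore suffices to test convergence on functions in a single $\calF_m$.

\subsection{Entropy}\label{sEntropy}
A $T$-invariant probability measure on $Y$ has entropy at most $1$. In case of equality it is invariant under the subgroup contracted by $T$; see \cite[\S9]{MT} or \cite[\S7]{EL}. Applying this also to $T^{-1}$, we see that a measure of entropy $1$ is $G_1$-invariant. Its lift to $\calG$ is then the product of Haar measure on $G_1$ and a measure on $\calG/G_1$ invariant under the dense image of $\Gamma$. Hence \emph{every $T$-invariant probability measure other than Haar measure has entropy less than $1$.}

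We write $\Ent_\mu(F)$ for the Shannon entropy of a function $F$ with finitely many values.

\subsection{Notations}
The symbols $O$, $\ll$, $\asymp$ and $o$ have their usual meaning. Implied constants may depend on $\Gamma$ and on quantities that have been fixed, but never on the term of the sequence.

\section{Outline of proof}
Theorem \ref{tQUE} follows from three properties of a suitable lift $\mu=|\psi|^2dx$ of $\phi$ to $Y$. Label the factors so that $|L_1|$ is the largest parameter and $|L_2|$ is the smallest.

\smallskip\noindent\textbf{1.(Invariance)}
The measure $\mu$ is asymptotic to $S_\phi$, and
\[\norm{T_*\mu-\mu}\ll\omega+1/\log L_+.\]
The function $\psi$ is $K_2$-invariant, and its spectral parameters for $\lap_2$ are within $\omega$ of $L_2$ (Proposition \ref{pLift}).

\smallskip\noindent\textbf{2.(Non-concentration)}
For every $w>0$ there is $\kappa>0$ such that $(t,\kappa)$-sparse sets eventually have $\mu$-measure less than $w$, provided that $t/\log L_-\to\infty$ and $\omega t\to0$ (Proposition \ref{pAmp}).

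\smallskip\noindent\textbf{3.(Rigidity)}
If $\mu$ does not tend to Haar measure, then sparse sets carry a proportion of its mass which does not depend on $\kappa$ (Theorem \ref{tRIGID}).

\begin{proof}[\textbf{Proof of Theorem \ref{tQUE}}]
It suffices to prove the conclusion along a subsequence of any given subsequence. We may therefore assume that the labelling is fixed, that the normalized energies converge to some $\bfE$, and that $\mu\to\mu_\infty$. Put $\calJ=\set{j\colon E_j>0}$, so that $1\in\calJ$ and $2\notin\calJ$.

The hypotheses say that $(\omega+1/\log L_+)\log L_-\to0$. So we can choose integers $R$ with
\[R/\log L_-\to\infty,\qquad R(\omega+1/\log L_+)\to0.\]
By the invariance property, $R\norm{T_*\mu-\mu}\to0$.

Suppose that $\mu_\infty$ is not Haar measure. Take $w$ from Theorem \ref{tRIGID}, and then $\kappa$ from the non-concentration property. Theorem \ref{tRIGID} gives $(t,\kappa)$-sparse sets of measure at least $w$, with $t\asymp R$. Then $t/\log L_-\to\infty$ and $\omega t\to0$, which contradicts non-concentration. Hence $\mu_\infty$ is Haar measure, and both assertions follow.
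\end{proof}

Corollary \ref{cUniform} follows, since counterexamples with $\theta\to0$ would form a sequence to which Theorem \ref{tQUE} applies with $\omega=0$.

The first two properties are established in Sections \ref{sLift} and \ref{sAmp}. For the third, we code a $T$-orbit of length $\ell$ by an arc of length $e^{-\ell}$ on the boundary of the first plane. If $\mu_\infty$ is not Haar measure, then a definite part of $\mu$ is coded by a set $A$ of polynomially small length. Moving along $G_2$ acts on the boundary by elements of $\Gamma$, and in Section \ref{sExp} we show that very few of these nearly preserve $A$. In Section \ref{sRigid} we choose $\ell$ so that consecutive blocks of the orbit are almost independent. Two typical orbits which are related by elements that do not nearly preserve $A$ would then lose entropy in most blocks, which is impossible. So typical points have few typical neighbors. Theorem \ref{tSCAR} is proved in Section \ref{sScar}.

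\section{Micro Local Lift}\label{sLift}
The usual lift \cite{Lin01,BL} gives equal weights to a range of the $\phi_n$, and it is asymptotically invariant only in the weak sense. We choose the weights so as to get an approximate eigenvector of $H_1$.

\begin{prop}\label{pLift}
Let $L=L_+$ be large, let $1\in\calJ$, and assume that $L_j\gg L$ for $j\in\calJ$. Let $\omega\leq1$ and let $\phi\in\calV(\bfL,\omega)$ be a unit vector. There is a unit vector $\psi=\sum_{n\in\bbZ^\calJ}c_n\phi_n$ such that
\begin{gather}
\pr{f\psi}{\psi}=S_\phi(f)+O_f(L^{-1/10})\qquad(f\in\calF_m,\ m\in\bbZ^\calJ),\label{eLift1}\\
\norm{(H_1-2iL_1)\psi}\ll\omega+1/\log L.\label{eLift2}
\end{gather}
\end{prop}

Integrating \eqref{eLift2} gives $\norm{\psi\circ T-e^{iL_1}\psi}\ll\omega+1/\log L$, and Cauchy--Schwarz turns this into the bound on $\norm{T_*\mu-\mu}$. If $2\notin\calJ$, then the construction commutes with $K_2$ and $\lap_2$. This gives the invariance property.

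\begin{proof}
For $j\in\calJ$, let $\phi^j$ be obtained from $\phi$ by multiplying its $k$'th eigencomponent by $r_{k,j}-L_j$. Then $\norm{\phi^j}\leq\omega$ and
\begin{equation}\label{eLadder}
E_j^\pm\phi_n=(2iL_j+1\pm2n_j)\phi_{n\pm e_j}+2i\phi^j_{n\pm e_j}.
\end{equation}

Fix a real $\chi\in C_c^\infty(-\frac9{10},-\frac35)$ with $\int\chi^2=\pi$. Define a smooth function on $\bbR/\pi\bbZ$ by
\[v(\theta)=(\theta\log L)^{-1/2}\chi\Big(\frac{\log\theta}{\log L}\Big),\qquad0<\theta<\pi.\]
It is a unit vector for $d\theta/\pi$, it is supported in $[L^{-9/10},L^{-3/5}]$, and $\norm{\theta v'}\ll1$. In particular $\norm{v'}\ll L^{9/10}$. Write $v=\sum\hat v(n)e^{2in\theta}$ and put $c_n=\prod_{j\in\calJ}\hat v(n_j)$.

Let $f\in\calF_m$ and $b_n=\pr{f\phi_n}{\phi_{n+m}}$, so that $b_{-m}=S_\phi(f)$. Substituting \eqref{eLadder} in the identity
\[\pr{E_j^+(f\phi_n)}{\phi_{n+m+e_j}}=-\pr{f\phi_n}{E_j^-\phi_{n+m+e_j}}\]
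gives
\[(2iL_j+1+2n_j)b_{n+e_j}=(2iL_j+1+2n_j+2m_j)b_n+O_f(1).\]
Hence $b_{n+e_j}-b_n\ll_f1/L$, and so $b_n=S_\phi(f)+O_f((1+\norm n)/L)$. Now
\[\pr{f\psi}\psi=\sum_nc_n\bar c_{n+m}b_n.\]
By Parseval's identity, $\sum c_n\bar c_{n+m}=1+O_m(L^{-3/5})$ and $\sum\norm n^2|c_n|^2\ll L^{9/5}$. Cauchy--Schwarz now gives \eqref{eLift1}.

By \eqref{eLadder}, up to an error of norm at most $2\omega$, applying $H_1$ to $\psi$ amounts to replacing $v$ in the first coordinate by
\[Dv=(2iL_1+1)\cos(2\theta)v+\sin(2\theta)v'.\]
We have
\[Dv-2iL_1v=(2iL_1+1)(\cos2\theta-1)v+(\sin2\theta-2\theta)v'+(v+2\theta v').\]
The first two terms have norm $O(L^{-1/5})$. The last one equals
\[2\theta^{-1/2}(\log L)^{-3/2}\chi'(\log\theta/\log L)\]
and has norm $O(1/\log L)$. This proves \eqref{eLift2}.
\end{proof}

\section{Amplification}\label{sAmp}
The non-concentration property comes from the Fej\'er kernel amplifier of Brooks and Lindenstrauss \cite{BL}. We give the construction, since we need its dependence on the spectral parameter.

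\begin{prop}\label{pAmp}
Fix an integer $M\geq2$ and let $\kappa=1/(800M^2)$. Consider a sequence of $K_2$-invariant unit vectors $\psi\in L^2(Y)$ whose spectral parameters for $\lap_2$ are within $\omega$ of $L_2\in\calR$. Put $\Lambda=2+|L_2|$. If $t/\log\Lambda\to\infty$, $\omega t\to0$, and $B$ is $(t,\kappa)$-sparse, then
\[\limsup\int_B|\psi|^2\leq\frac2{M-1}.\]
\end{prop}

\begin{proof}
Let $t_0=t/(200M^2)$. By Dirichlet's approximation theorem there is $q\in\set{t_0,2t_0,\ldots,100Mt_0}$ such that $q\operatorname{Re}L_2$ is within $2\pi/(100M)$ of $2\pi\bbZ$. Fix an even $\varphi\in C_c^\infty(-1,1)$ of integral one such that both $\varphi$ and $b(r)=\int\varphi(u)e^{iru}du$ are nonnegative on $\bbR$. Define
\[h(r)=b(r/\Lambda)\cdot\frac2{M-1}\sum_{j=1}^{M-1}\Big(1-\frac jM\Big)\cos(jqr).\]
The second factor is a weighted average of cosines, with frequencies $jq\in[t_0,t/2]$.

For imaginary $r$ we have $h(r)\geq1$. For real $r$, the positivity of the Fej\'er kernel gives $h(r)\geq-1/(M-1)$. If $r$ is real and $|r-L_2|\leq\omega$, then $b(r/\Lambda)\geq\cos1$ and each $jqr$ is within $2\pi/100+\omega t$ of $2\pi\bbZ$. So eventually $h\geq\frac12$ on the spectral support of $\psi$.

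Let $k$ be the radial kernel on $\bbH$ with Selberg transform $h$. As a function of the distance $\rho$ it is given by \cite[\S1.8]{Iwa}
\[k(\rho)=-\frac1{\sqrt2\,\pi}\int_\rho^\infty\frac{\check h'(u)\,du}{\sqrt{\cosh u-\cosh\rho}},\]
where $\check h$ is the corresponding weighted average of the functions $\Lambda\varphi(\Lambda(u\pm jq))$. The term with center $jq$ has derivative $O(\Lambda^2)$. On its support, with $\rho'=\max(\rho,jq-1)$, we have $\cosh u-\cosh\rho\geq(u-\rho')\sinh(jq-1)$. Therefore $k$ is supported in $\rho\leq t$, and
\[\norm k_\infty\ll\Lambda^2e^{-t_0/2}=\Lambda^2e^{-2\kappa t}.\]

Let $P$ be right convolution with $k$ along $G_2$. It projects to the $K_2$-invariant functions and then acts by $h$ on the spectrum of $\lap_2$. Put $u=\id_B\psi$ and $m=\norm u^2=\pr u\psi$. The spectral projection of $u$ to the parameters within $\omega$ of $L_2$ has norm at least $m$. Hence
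\[\pr{Pu}u\geq\frac{m^2}2-\frac m{M-1}.\]
On the other hand, since $B$ is sparse and $G_2(t)$ is symmetric,
\begin{align*}
|\pr{Pu}u|&\leq\norm k_\infty\int_Y\int_{G_2(t)}\id_B(x)\id_B(xg)\frac{|u(x)|^2+|u(xg)|^2}2\,dg\,dx\\
&\leq\norm k_\infty e^{\kappa t}\ll\Lambda^2e^{-\kappa t}.
\end{align*}
This tends to zero, and the proposition follows.
\end{proof}

\section{Expansion on the boundary}\label{sExp}
Fix a bounded Borel fundamental domain $\calD\subset\calG$ for $\Gamma$, and put
\[\Gamma_t=\Gamma\cap\calD\,G_2(t)\,\calD^{-1}.\]
This is a symmetric set of $O(e^t)$ elements, all of word length $O(t)$. Their first components lie in a fixed compact set, and for large $t$ all their components have norm at most $e^t$. We let $\Gamma$ act on $\bbP^1(\bbC)$ through its first component.

\begin{prop}\label{pExp}
For any $\kappa,\sigma\in(0,1)$ there are an integer $b\geq1$ and $c\in(0,1)$ such that the following holds for all large $t$, with $\delta=e^{-bt}$. If $A\subset\bbP^1(\bbR)$ is a nonempty union of arcs of length at least $\delta$, and $|A|\leq\delta^\sigma$, then
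\[\sharp\set{\beta\in\Gamma_t\colon|\beta A\cap A|\geq\delta^c|A|}\leq e^{\kappa t}.\]
\end{prop}

The proof follows the scheme of Bourgain and Gamburd \cite{BG}, which was carried over to noncompact groups in \cite{BY,BIS}. We need it for an arbitrary subset of $\Gamma_t$ of exponential size, with constants that do not depend on the subset.

\subsection{Escape from subgroups}
The next lemma is a variant of the commutator argument of \cite{BoL,BL}.

\begin{lem}\label{lDioph}
There is an integer $C_0\geq1$ such that for all $s\geq1$ and $z,z'\in\bbP^1(\bbC)$, the set of $\gamma\in\Gamma$ with
\[\max_j\|\gamma^{(j)}\|\leq e^s,\qquad\dist(\gamma z,z')\leq e^{-C_0s}\]
is contained in a left coset of an abelian subgroup of $\Gamma$.
\end{lem}

\begin{proof}
Fix $\gamma_0$ in the set, and let $\beta=\gamma_0^{-1}\gamma$ and $\beta'=\gamma_0^{-1}\gamma'$ for two elements $\gamma,\gamma'$ of the set. We must show that $\beta$ and $\beta'$ commute.

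Their components have norm at most $e^{2s}$, and they move $z$ by at most $2e^{(2-C_0)s}$. Conjugate their first components by an element of $\mathrm{SU}(2)$ taking $z$ to $\infty$. We obtain matrices $M,M'\in\mathrm{SL}(2,\bbC)$ whose lower left entries are $O(e^{(4-C_0)s})$. Now
\[2-\operatorname{tr}(MM'M^{-1}M'^{-1})=\det(MM'-M'M).\]
The right side is a quartic form in the entries which vanishes when both matrices are upper triangular. So it is $O(e^{(10-C_0)s})$.

By Section \ref{sLattices} this number is an algebraic integer of $F$. Its other conjugates are $O(e^{8s})$ at the split places and $O(1)$ at the remaining ones. If $C_0$ is large, its norm to $\bbQ$ has absolute value less than one, so it vanishes. The commutator of $\beta$ and $\beta'$ is then a unipotent element of the division algebra $\calA$, and hence it is trivial.
\end{proof}

\subsection{Smoothing}
For a finite measure $\nu$ on $G$ put $\nu_\delta(g)=\nu(gU_\delta)/|U_\delta|$. We say that a probability measure $\nu$ is \emph{$(\kappa,\epsilon,\delta)$-diffuse} if
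\[\nu\set{g\colon\dist(gz,z')\leq\rho}\leq\delta^{-\epsilon}\rho^\kappa\qquad(\rho\geq\delta,\ z,z'\in\bbP^1(\bbC)).\]

\begin{lem}\label{lFlat}
For any $\kappa,\alpha\in(0,1)$ there is $\epsilon>0$ such that the following holds for every compact $\Omega\subset G$ and all sufficiently small $\delta$. If $\nu$ is a $(\kappa,\epsilon,\delta)$-diffuse probability measure on $\Omega$ and $\norm{\nu_\delta}_2\geq\delta^{-\alpha}$, then
\[\norm{(\nu*\nu)_\delta}_2\leq\delta^\epsilon\norm{\nu_\delta}_2.\]
\end{lem}

\begin{proof}
See Appendix \ref{sFlat}.
\end{proof}

\subsection{Proof of Proposition \ref{pExp}}
Put $\kappa'=\kappa/(3C_0)$, and let $\epsilon$ be given by Lemma \ref{lFlat} for the pair $(\kappa',\sigma/4)$. Choose an even integer $m\geq\kappa'/\epsilon$ and an integer $p\geq2/\epsilon$, and set
\[b=C_0m,\qquad c=\frac\sigma{2^{p+3}m}.\]
Suppose that the set $\calE$ in the proposition has more than $e^{\kappa t}$ elements. Let $\eta$ be the uniform probability measure on $\calE\cup\calE^{-1}$, and let $\nu^n$ be the image of $\eta^{*n}$ in $G_1$. For $n\leq2^pm$ these measures are supported in a compact set which does not depend on $t$.

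We first show that $\nu^n$ is diffuse for $n\geq m$. By \eqref{eRD}, $\norm{\lambda(\eta)}\leq e^{-\kappa t/3}$ for large $t$. If $Z\subset\Gamma$ is an abelian subgroup, then $\ell^2(\Gamma/Z)$ is weakly contained in $\lambda$. Since $\eta^{*j}(\gamma Z)$ is a matrix coefficient of $\eta^{*j}$ in this representation, it is at most $e^{-j\kappa t/3}$.

Let $\delta\leq\rho\leq1$ and $j=\lfloor\log(1/\rho)/(C_0t)\rfloor$, so that $j\leq m$. If $j\geq1$, condition on the $n-j$ rightmost factors of the random product, and apply Lemma \ref{lDioph} with $s=jt$ to the product of the other $j$. This gives
\[\nu^n\set{g\colon\dist(gz,z')\leq\rho}\leq e^{-j\kappa t/3}\leq e^{\kappa t/3}\rho^{\kappa'}=\delta^{-\kappa'/m}\rho^{\kappa'}.\]
For $j=0$ the same bound is trivial. So $\nu^n$ is $(\kappa',\epsilon,\delta)$-diffuse.

Any probability measure satisfies $\norm{\nu_\delta}_2\ll\delta^{-3/2}$. Since $p\epsilon\geq2$, repeated use of Lemma \ref{lFlat} yields $n\in\set{m,2m,4m,\ldots,2^pm}$ such that $\nu=\nu^n$ satisfies
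\[\norm{\nu_\delta}_2\leq\delta^{-\sigma/4}.\]

We now estimate $I=\int|gA\cap A|\,d\nu(g)$ in two ways. Let $\pi$ be the quasi-regular unitary representation of $G_1$ on $L^2(\bbP^1(\bbR))$. For $g$ in a compact set, $\pr{\pi(g)\id_A}{\id_A}\asymp|gA\cap A|$. Thus $\pr{\pi(\eta)\id_A}{\id_A}\gg\delta^c|A|$. As $\pi(\eta)$ is self-adjoint and $n$ is even, Jensen's inequality gives
\[I\gg\pr{\pi(\eta)^n\id_A}{\id_A}\gg\delta^{cn}|A|\geq\delta^{\sigma/8}|A|.\]

For the upper bound let $A'=U_\delta A$. Then $|A'|\ll|A|$, because $A$ is a union of arcs of length at least $\delta$. Let $\Omega$ be a fixed compact set containing the support of $\nu_\delta$. By Fubini's theorem $\int_\Omega|gA'\cap A|\,dg\ll|A|^2$, and therefore $\int_\Omega|gA'\cap A|^2dg\ll|A|^3$. Hence
\[I\leq\int\nu_\delta(g)|gA'\cap A|\,dg\ll\delta^{-\sigma/4}|A|^{3/2}\leq\delta^{\sigma/4}|A|.\]
For large $t$ the two bounds contradict each other.\qed

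\section{A Finitary Rigidity Theorem}\label{sRigid}
In this section we prove Theorem \ref{tRIGID}. The limit $\mu_\infty$ is $T$-invariant, and
\begin{equation}\label{eStat}
\norm{T^n_*\mu-\mu}=o(1)\qquad\text{uniformly for }0\leq n\ll R.
\end{equation}
Partition $Y$ into finitely many small sets with $\mu_\infty$-null boundary, and lift each of them continuously to $\calG$. This gives a bounded fundamental domain $\calD$ for which the representative $\bar x\in\calD$ of $x\in Y$ is continuous at $\mu_\infty$-almost every $x$. We apply Section \ref{sExp} with this $\calD$.

\subsection{Coding}
Define a cocycle $\gamma\colon Y\times\calG\to\Gamma$ by $\bar xg=\gamma(x,g)\overline{xg}$. It satisfies $\gamma(x,gg')=\gamma(x,g)\gamma(xg,g')$. Put
\[\gamma_n(x)=\gamma(x,a^n),\qquad\xi(x)=\bar x^{(1)}\cdot\infty\in\bbP^1(\bbR).\]
If $g\in G_2(t)$, then $\gamma(x,g)\in\Gamma_t$, and comparing first components gives
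\begin{equation}\label{eBoundary}
\xi(x)=\gamma(x,g)\,\xi(xg).
\end{equation}

\begin{lem}\label{lCode}
The following hold uniformly for $n\geq1$. If $\gamma_n(x)=\gamma_n(x')$, then $\dist(\xi(x),\xi(x'))\ll e^{-n}$. Conversely, $\gamma_n(x)$ takes $O(1)$ values as $\xi(x)$ ranges over an arc of length $e^{-n}$. In particular $\gamma_n$ takes $O(e^n)$ values.
\end{lem}

\begin{proof}
We have $\gamma_n(x)=\bar xa^n(\overline{T^nx})^{-1}$, so all its components except the first are bounded. The first component maps $i$ to within a bounded distance of $\bar x^{(1)}(e^ni)$, which is the point at time $n$ on the geodesic ray from $\bar x^{(1)}i$ to $\xi(x)$. This point is within a bounded distance of the point at time $n$ on the ray from $i$ to $\xi(x)$. Two rays from $i$ are $O(1)$ apart at time $n$ exactly when their endpoints are $O(e^{-n})$ apart. The lemma now follows from the discreteness of $\Gamma$.
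\end{proof}

\subsection{Choice of scale}
Let $p_n(\alpha)=\mu\set{x\colon\gamma_n(x)=\alpha}$, and define the local entropy at scale $n$ by
\[J_n(x)=\min\Big\{2,\,-\frac1n\log p_n(\gamma_n(x))\Big\}.\]
By Lemma \ref{lCode}, $\mu\set{J_n=2}\ll e^{-n}$.

\begin{lem}\label{lDeficit}
There is $\sigma\in(0,\frac14)$, depending only on $\mu_\infty$, such that if $R\leq n\ll R$, then eventually
\[\mu\set{J_n\leq1-2\sigma}\geq\sigma.\]
\end{lem}

\begin{proof}
By Section \ref{sEntropy}, the entropy of $\mu_\infty$ is less than $1-4\sigma$ for some $\sigma>0$. The function $\gamma_n$ is determined by the finitely valued functions $\gamma_1\circ T^j$, $0\leq j<n$. So we can fix $n_0$ with $\Ent_{\mu_\infty}(\gamma_{n_0})\leq(1-4\sigma)n_0$.

The function $\gamma_{n_0}$ is continuous $\mu_\infty$-almost everywhere. By \eqref{eStat}, its distribution under $T^j_*\mu$ tends to its distribution under $\mu_\infty$, uniformly for $j\leq n$. Cutting the orbit into blocks of length $n_0$ and using subadditivity, we obtain
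\[\int J_n\,d\mu\leq\frac1n\Ent_\mu(\gamma_n)\leq1-4\sigma+o(1).\]
By Markov's inequality, eventually $\mu\set{J_n>1-2\sigma}\leq\frac{1-3\sigma}{1-2\sigma}\leq1-\sigma$.
\end{proof}

Next we find a scale at which the local entropy of a long orbit agrees with that of most of its blocks.

\begin{lem}\label{lStable}
Fix positive integers $b,N,I$. Eventually there is $t\in\set{R,NR,\ldots,N^{I-1}R}$ such that, with $\ell=bt$, the function
\[V(x)=\frac1N\sum_{j=0}^{N-1}\big|J_\ell(T^{j\ell}x)-J_{N\ell}(x)\big|^2\]
satisfies $\int V\,d\mu\leq5/I$.
\end{lem}

\begin{proof}
Consider any of these values of $\ell$. To $x$ attach the tuple with entries $\alpha_j=\gamma_\ell(T^{j\ell}x)$, $0\leq j<N$. Their product is $\gamma_{N\ell}(x)$, so $p_{N\ell}(\gamma_{N\ell}(x))$ is at least the probability of the tuple. The tuples of probability less than $e^{-\sqrt\ell}\prod_jp_\ell(\alpha_j)$ have total probability at most $e^{-\sqrt\ell}$. By \eqref{eStat}, the set where some $J_\ell\circ T^{j\ell}$ equals $2$ has measure $o(1)$. Hence, outside a set of measure $o(1)$,
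\[J_{N\ell}\leq\frac1N\sum_jJ_\ell\circ T^{j\ell}+\ell^{-1/2}.\]
Expand the square in $V$, use this inequality in the cross term, and apply \eqref{eStat} again. This gives
\[\int V\,d\mu\leq\int J_\ell^2\,d\mu-\int J_{N\ell}^2\,d\mu+o(1).\]
When summed over the $I$ values of $\ell$, the right sides telescope to at most $4+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{tRIGID}}
Let $\sigma$ be as in Lemma \ref{lDeficit}. We prove the theorem with $w=\sigma/2$. Given $\kappa\in(0,1)$, let $b$ and $c$ be the constants of Proposition \ref{pExp} for the pair $(\kappa/2,\sigma/2)$, and set
\[\epsilon=\min(c/12,\sigma/2),\qquad N=\lceil4/c\rceil,\qquad I=\lceil20/(\sigma\epsilon^3)\rceil.\]
Take $t$, $\ell=bt$ and $V$ from Lemma \ref{lStable}, so that $R\leq t\leq N^IR$. Put $\delta=e^{-\ell}$.

\smallskip\emph{Typical points.} Let
\[B'=\set{x\colon J_{N\ell}(x)\leq1-2\sigma,\ V(x)\leq\epsilon^3}.\]
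The two lemmas give $\mu(B')\geq3\sigma/4$. For $x\in B'$ define its \emph{level} $s(x)$ to be the least multiple of $\epsilon$ which is at least $J_{N\ell}(x)+\epsilon$. There are at most $1/\epsilon$ levels, and all of them lie in $(0,1-\sigma]$. By construction,
\begin{gather}
p_{N\ell}(\gamma_{N\ell}(x))\leq e^{-(s(x)-2\epsilon)N\ell},\label{eLong}\\
\sharp\set{0\leq j<N\colon J_\ell(T^{j\ell}x)>s(x)}\leq\epsilon N.\label{eBlocks}
\end{gather}

\smallskip\emph{Exceptional lattice elements.} For a level $s$, let $A_s$ be the $\delta$-neighborhood of $\set{\xi(x)\colon J_\ell(x)\leq s}$. At most $e^{s\ell}$ elements $\alpha$ satisfy $p_\ell(\alpha)\geq e^{-s\ell}$. So Lemma \ref{lCode} gives $|A_s|\ll\delta e^{s\ell}$, and eventually $|A_s|\leq\delta^{\sigma/2}$.

Let $\calE$ consist of all $\beta\in\Gamma_t$ with $|\beta A_s\cap A_s|\geq\delta^c|A_s|>0$ for some level $s$, together with their inverses. By Proposition \ref{pExp},
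\begin{equation}\label{eFew}
\sharp\calE\ll e^{\kappa t/2}.
\end{equation}

Fix $\beta\in\Gamma_t\setminus\calE$ and a level $s$. We claim that $\gamma_\ell(x)$ takes $O(e^{(s-c)\ell})$ values as $(x,g)\in Y\times G_2(t)$ ranges over the pairs satisfying
\begin{equation}\label{eOneBlock}
\gamma(x,g)=\beta,\qquad J_\ell(x)\leq s,\qquad J_\ell(xg)\leq s.
\end{equation}
Indeed, $\beta$ acts on the boundary with bounded distortion. So by \eqref{eBoundary}, for any such pair, $A_s\cap\beta A_s$ contains an arc of length $\gg\delta$ centered at $\xi(x)$. A $\delta$-separated set of these points $\xi(x)$ therefore has
\[\ll\delta^{-1}|A_s\cap\beta A_s|\ll e^{(s-c)\ell}\]
elements. The claim now follows from Lemma \ref{lCode}.

\smallskip\emph{Counting pairs of orbits.} For $(x,g)\in Y\times G_2(t)$ and $0\leq j<N$, write
\[x_j=T^{j\ell}x,\qquad\beta_j=\gamma(x_j,g),\qquad\alpha_j=\gamma_\ell(x_j),\qquad\alpha_j'=\gamma_\ell(x_jg).\]
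Since $g$ commutes with $a$, the cocycle identity gives $\beta_j\alpha_j'=\alpha_j\beta_{j+1}$.

The pair $(\beta_j,\alpha_j)$ leaves only $O(1)$ possibilities for $\beta_{j+1}$. To see this, note that $\alpha_j$ determines $\xi(x_j)$ to within $O(\delta)$. By \eqref{eBoundary}, $\xi(x_jg)$ is then also determined to within $O(\delta)$. By Lemma \ref{lCode} there are $O(1)$ possibilities for $\alpha_j'$, and hence for $\beta_{j+1}$.

For a level $s$, let $\calZ_s$ be the set of values $\gamma_{N\ell}(x)=\alpha_0\cdots\alpha_{N-1}$ arising from pairs $(x,g)$ such that
\[x,xg\in B',\qquad s(xg)\leq s(x)=s,\qquad\beta_j\notin\calE\ \text{ for all }0\leq j<N.\]
Apply \eqref{eBlocks} to both $x$ and $xg$. It shows that $J_\ell(x_j)\leq s$ and $J_\ell(x_jg)\leq s$ for all but at most $2\epsilon N$ indices $j$. Call the indices where both inequalities hold good.

There are at most $2^N$ choices for the set of good indices and $O(e^t)$ choices for $\beta_0$. Now choose $\alpha_0,\beta_1,\alpha_1,\ldots$ in turn. By the claim concerning \eqref{eOneBlock}, there are $O(e^{(s-c)\ell})$ choices for $\alpha_j$ when $j$ is good. There are $O(e^\ell)$ choices otherwise, and $O(1)$ choices for each $\beta_{j+1}$. Since $1-(s-c)\leq2$, we obtain
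\[\sharp\calZ_s\ll e^t\,e^{(s-c+4\epsilon)N\ell}.\]
Combining this with \eqref{eLong} gives
\[\mu\set{x\colon\gamma_{N\ell}(x)\in\calZ_s}\ll e^{t-(c-6\epsilon)N\ell}\leq e^{t-2\ell}\leq e^{-\ell}.\]

\smallskip\emph{The sparse set.} Define
\[B=\set{x\in B'\colon\gamma_{N\ell}(x)\notin\calZ_s\text{ for every level }s}.\]
This is a Borel set, and eventually $\mu(B)\geq\sigma/2$.

Suppose that $x,xg\in B$ with $g\in G_2(t)$. If $s(xg)\leq s(x)$, then some $\beta_j$ lies in $\calE$, by the definition of $B$. Otherwise, apply the same reasoning to the pair $(xg,g^{-1})$. This replaces each $\beta_j$ by its inverse, and $\calE$ is symmetric, so again some $\beta_j$ lies in $\calE$.

For given $x$, $j$ and $\beta$, the condition $\beta_j=\beta$ says that $g\in\bar x_j^{-1}\beta\calD$. This confines $g$ to a subset of $G_2$ of measure $O(1)$. By \eqref{eFew}, for every $x\in B$,
\[\left|\set{g\in G_2(t)\colon xg\in B}\right|\ll N\,\sharp\calE\ll e^{\kappa t/2}.\]
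Hence $B$ is eventually $(t,\kappa)$-sparse.\qed

\section{Scarring on a compact flat}\label{sScar}
We now prove Theorem \ref{tSCAR}. The diagonal subgroup of $\calG$ has a compact orbit on $Y$ \cite{PR}. After conjugating $\Gamma$, we may therefore assume that the flat $\set{z\in\calH\colon x_1=\cdots=x_d=0}$ has compact image $Z$ in $X$. Here $z_j=x_j+iy_j$. In this section we use the unnormalized Riemannian measure on $X$.

Fix a nonzero $\chi\in C_c^\infty(-1,1)$ and put $\tau=\frac17\log L_-$. Define
\[F(z)=\prod_jy_j^{1/2}\,\chi\Big(\frac{\log y_j}\tau\Big)\chi(e^{2\tau}x_j).\]
On the support of $F$ we have $|x_j|/y_j\leq e^{-\tau}$, so the support lies within $O(e^{-\tau})$ of the flat. For $r\in\bbR^d$ write $y^{ir}=\prod_jy_j^{ir_j}$. Direct differentiation gives
\[(\lap_j+\tfrac14+r_j^2)(y^{ir}F)=y^{ir}(r_jF_j+\tilde F_j).\]
Here $F_j$ and $\tilde F_j$ do not depend on $r$, they vanish outside the support of $F$, and
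\[\norm{F_j}\ll\norm F/\tau,\qquad\|\tilde F_j\|\ll e^{6\tau}\norm F\ll L_j\norm F/\tau.\]

Let $\Theta f(z)=\sum_{\gamma\in\Gamma}f(\gamma z)$. Since $\Gamma$ is torsion free and co-compact, there is $\rho>0$ such that $d(z,\gamma z)\geq2\rho$ for all $z$ and all $\gamma\neq1$. If two distinct points of a $\Gamma$-orbit lie in the support of $F$, then for large $\tau$ their vectors $(\log y_j)_j$ are more than $\rho$ apart.

Let $W$ be a Schwartz function on $\bbR^d$ such that $\int W(s)e^{is\cdot u}ds=0$ for $\norm u\geq\rho$, and let $f$ be supported in the support of $F$. Expanding the square, all cross terms integrate to zero, and we get
\begin{equation}\label{eOrth}
\int_{\bbR^d}W(s)\,\|\Theta(y^{i(\bfL+s)}f)\|^2_{L^2(X)}\,ds=\norm f^2_{L^2(\calH)}\int W(s)\,ds.
\end{equation}

Fix such a $W\geq0$ of integral one. Formula \eqref{eOrth} applies also to $W$ times any polynomial. Write $r=\bfL+s$ and $\Phi_s=\Theta(y^{ir}F)$. Then the $W$-average of $\norm{\Phi_s}^2$ is $\norm F^2$, while the $W$-average of
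\[\norm s^2\norm{\Phi_s}^2+\sum_j\frac{\tau^2}{L_j^2}\norm{(\lap_j+\tfrac14+r_j^2)\Phi_s}^2\]
is $O(\norm F^2)$. Hence there is $s=O(1)$ for which $\Phi=\Phi_s$ is nonzero and
\[\norm{(\lap_j+\tfrac14+r_j^2)\Phi}\ll\frac{r_j}\tau\norm\Phi\qquad(1\leq j\leq d).\]

Put $\bfL'=r$. Since $|r_{k,j}^2-r_j^2|\geq r_j|r_{k,j}-r_j|$, for a large constant $C$ the projection of $\Phi$ to $\calV(\bfL',C/\log L_-)$ has squared norm at least $\frac12\norm\Phi^2$. Let $\phi$ be this projection, normalized. Then $|\pr\phi\Phi|^2\geq\frac12\norm\Phi^2$. By Cauchy--Schwarz, at least half of the mass of $\phi$ lies on the support of $\Phi$, which is within $O(e^{-\tau})$ of $Z$.\qed

\appendix
\section{Flattening}\label{sFlat}
Lemma \ref{lFlat} is a form of the flattening lemma of \cite{BG}; see also \cite{BY,BIS}. We derive the version used above from two known theorems. Write $N(A,\rho)$ for the least number of balls of radius $\rho$ needed to cover $A\subset G$.

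\subsection{Two theorems on product sets}
The first is the product theorem of de Saxc\'e \cite{deS}, in the form of \cite[Theorem 1.2]{HS}. There is a neighborhood $U$ of the identity in $G$ such that for each $\kappa_0>0$ there is $\epsilon_0\in(0,1)$ with the following property, for all small $\delta$. Suppose that $W\subset U$ satisfies
\begin{enumerate}
\item $N(W,\delta)\leq\delta^{-3+\kappa_0}$,
\item $N(W,\rho)\geq\delta^{\epsilon_0}\rho^{-\kappa_0}$ for all $\rho\geq\delta$,
\item $W$ does not lie within $\delta^{\epsilon_0}$ of a proper closed connected subgroup.
\end{enumerate}
Then $N(WWW,\delta)\geq\delta^{-\epsilon_0}N(W,\delta)$.

The second is Tao's noncommutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao}. Let $M\geq2$, and let $A,A'$ be nonempty open precompact subsets of a unimodular group, with
\[\norm{\id_A*\id_{A'}}_2^2\geq|A|^{3/2}|A'|^{3/2}/M.\]
Then there are an open precompact symmetric set $H$ and an element $x$ such that $HH$ is covered by $M^{O(1)}$ left translates of $H$, and
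\[|H|\leq M^{O(1)}|A|^{1/2}|A'|^{1/2},\qquad|A\cap xH|\geq M^{-O(1)}|A|.\]

\subsection{Proof of Lemma \ref{lFlat}}
Let $\epsilon_0$ correspond to $\kappa_0=\min(\kappa,\alpha)$. Suppose that the conclusion fails for some small $\epsilon$, and put $Q=\norm{\nu_\delta}_2$. We write $u\lessapprox v$ for $u\leq\delta^{-O(\epsilon)}v$, with an absolute constant in the exponent, and $u\approx v$ if also $v\lessapprox u$. For small $\delta$, this notation absorbs powers of $\log(1/\delta)$ and constants depending on $\Omega$.

Using a maximal $\delta/2$-separated set, partition $\Omega$ into $O(\delta^{-3})$ cells of diameter at most $\delta$. The cells of mass less than $\delta^{10}$ have total mass $O(\delta^7)$, and their contribution to $\norm{(\nu*\nu)_\delta}_2$ is negligible. Sort the other cells into $O(\log(1/\delta))$ classes, in each of which the masses agree up to a factor of $2$.

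For a class, let $p\leq1$ be its total mass and let $A$ be the open $C\delta$-neighborhood of its union, where $C$ is large in terms of $\Omega$. Then $p\leq\int_A\nu_\delta\leq|A|^{1/2}Q$. Two classes, with data $(p,A)$ and $(p',A')$, contribute to $(\nu*\nu)_\delta$ at most a constant times
\[\frac{pp'}{|A||A'|}\,\id_A*\id_{A'}.\]
So for some pair of classes,
\[Q\lessapprox\frac{pp'}{|A||A'|}\norm{\id_A*\id_{A'}}_2.\]
By Young's inequality the right side is at most $pp'|A|^{-1/2}\leq p'Q$, and also at most $pp'|A'|^{-1/2}\leq pQ$. It follows that
\[p\approx p'\approx1,\qquad|A|\approx|A'|\approx Q^{-2},\qquad\norm{\id_A*\id_{A'}}_2^2\gtrapprox|A|^3.\]

Take $H$ and $x$ from Tao's theorem. Intersect $A\cap xH$ with a suitable ball of small fixed radius to get an open set $S$ with $|S|\approx|A|$ and
\[W=S^{-1}S\subset H^2\cap U.\]
An element $hu$ with $h\in W^3$ and $u\in U_\delta$ equals $(hs^{-1})(su)$ for every $s\in S$. This gives Ruzsa's inequality
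\[|W^3U_\delta|\,|S|\leq|W^3S^{-1}|\,|SU_\delta|\leq|H^7|\,|AU_\delta|\lessapprox|A|^2.\]
Since $W$ contains a left translate of $S$, we conclude that
\begin{equation}\label{eTripling}
N(W^3,\delta)\approx N(W,\delta)\approx\delta^{-3}|A|\lessapprox\delta^{-3+2\alpha}.
\end{equation}
In particular condition (1) holds if $\epsilon$ is small.

The cells of the first class which come within $C\delta$ of $S$ have total mass $\gg p|S|/|A|$. So the $(C+1)\delta$-neighborhood $S'$ of $S$ has $\nu(S')\gtrapprox1$. Since $\nu$ is diffuse, a ball of radius $O(\rho)$ with $\delta\leq\rho\leq1$ has mass $\lessapprox\rho^\kappa$. Therefore
\[N(W,\rho)\geq N(S,\rho)\gtrapprox\rho^{-\kappa},\]
which gives condition (2).

A proper closed connected subgroup of $G$ is solvable, so it fixes a point $z\in\bbP^1(\bbC)$. Suppose that $W$ lies within $\delta^{\epsilon_0}$ of such a subgroup, and fix $s\in S$. Then $\dist(gz,sz)\ll\delta^{\epsilon_0}$ for all $g\in S'$, so $\nu(S')\lessapprox\delta^{\kappa\epsilon_0}$. This is impossible if $\epsilon$ is small compared with $\kappa\epsilon_0$, and so condition (3) holds.

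The product theorem now gives $N(W^3,\delta)\geq\delta^{-\epsilon_0}N(W,\delta)$. This contradicts \eqref{eTripling} once $\epsilon$ is small enough in terms of $\kappa$ and $\alpha$.\qed

\end{document}
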